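\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\C}{{\bf C}}

\begin{document}
\begin{center}
{\LARGE\bf Cosmetic twist moves on links}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}
{\bf Abstract: }Can twisting some strands of a link give back the same link? We prove that there is one constant $n_0$, valid for all links and any number of strands, such that $n\geq n_0$ full twists change the link unless the twisting circle bounds a disk meeting the link at most once. In particular, outside a fixed finite set of orders, the generalized nugatory crossing conjecture holds for every knot. For each order $n\geq 2$ we obtain a second obstruction from iterated covers of the cyclic branched covers, and apply it to alternating knots.
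\end{quotation}

\vspace{20pt}

{\bf Introduction.} Przytycki \cite{P} showed that for $k>2$ a $t_k$ move ($k$ half twists of two parallel strands) multiplies a nonzero specialization of the Jones--Conway polynomial by $\pm a^{-k}$. Such a move therefore always changes the oriented link. No formula of this kind is known for a $\bar t_{2n}$ move ($n$ full twists of two antiparallel strands). It is conjectured that this move changes a knot unless it is nugatory.

The first part of the paper proves the conjecture for all $n$ beyond a universal bound, and does the same for Fox's twists on any number of strands. The tool is the complex volume of hyperbolic manifolds.

The second part reviews earlier work and then turns to small $n$, using signatures of covers.

The third part gives applications and says what remains open. We do not settle the original case $n=1$.

We begin with the definitions and the main statements.

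\begin{definition}
Let $L\subset S^3$ be a link and $c$ an unknotted circle disjoint from $L$. We write $L_n$ for the result of $n$ full twists of $L$ along a disk bounded by $c$. The circle is \emph{inessential} if it bounds a disk meeting $L$ transversely in at most one point, and \emph{essential} otherwise. The twist is \emph{cosmetic} if $c$ is essential, $n\neq 0$, and $L_n$ is isotopic to $L$ as an unoriented, unordered link.

If $c$ bounds a disk meeting $L$ in two points of opposite signs, we call $c$ a \emph{crossing circle}. The twist is then a $\bar t_{2n}$ move, also called a generalized crossing change of order $n$. It is \emph{nugatory} if $c$ bounds a disk in $S^3-L$.
\end{definition}

Twisting along an inessential circle does not change the link.

\begin{theorem}\label{main}
There is a constant $n_0$ such that no link admits a cosmetic twist with $|n|\geq n_0$.
\end{theorem}

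Every disk bounded by a crossing circle meets $L$ in an even number of points, so we get:

\begin{corollary}
If $|n|\geq n_0$, a $\bar t_{2n}$ move which preserves the isotopy type of a link is nugatory.
\end{corollary}

\begin{theorem}\label{pgroup}
Let $K$ be a knot with group $\pi$, and let $c$ be an unknotted circle with $lk(c,K)=0$. Suppose that $K_n$ is isotopic to $K$, where $n\neq0$, and that the prime $p$ divides $n$. Then $c$ is trivial in every finite $p$-group quotient of the commutator subgroup $\pi'$.
\end{theorem}

\begin{corollary}\label{alt}
If a prime alternating knot admits a cosmetic $\bar t_{2n}$ move, then every prime factor of $n$ divides the leading coefficient of its Alexander polynomial.
\end{corollary}

\section{Twists of large order, complex volume and the torus decomposition.}

All 3-manifolds are compact and oriented, with empty or toral boundary. ``Hyperbolic'' means that the interior has a complete hyperbolic structure of finite volume. We write $M(\gamma)$ for the Dehn filling along a slope $\gamma$.

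Let $\Vol(M)$ be the simplicial volume, normalized to agree with hyperbolic volume. If $M$ is cut along tori into pieces $M_i$, then $\Vol(M)\leq\sum\Vol(M_i)$, with equality when the tori are incompressible. Filling a hyperbolic manifold strictly decreases $\Vol$. See \cite[Section 6.5]{Th} and \cite{So}.

Let $Y$ be hyperbolic and let $T$ be one of its boundary tori. Scale the Euclidean structure of the cusp to have area one, and let $\ell(\gamma)$ be the resulting length of $\gamma\in H_1(T;\R)$. In all deformations below, the other cusps stay complete. We use the following part of the work of Hodgson and Kerckhoff.

\begin{theorem}[{\cite[Section 1 and Theorems 5.11, 5.12]{H-K}}]\label{HK}
There are constants $\ell_0,C>1$, independent of $Y$, with the following properties.
\begin{enumerate}
\item[(a)] Each $\gamma\in H_1(T;\R)$ with $\ell(\gamma)\geq\ell_0$ is the Dehn surgery coefficient of a hyperbolic structure, reached from the complete one by a deformation along the ray $\{t\gamma:t\geq1\}$.
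\item[(b)] Near each of these structures the deformation space is a smooth complex curve, locally parametrized by the surgery coefficient.
\item[(c)] The loss of volume and the visual area $\mathcal A$ of this structure both lie between $C^{-1}\ell(\gamma)^{-2}$ and $C\ell(\gamma)^{-2}$.
\end{enumerate}
\end{theorem}

These structures form a continuous family over the disk
$$\Omega=\{\gamma:\ell(\gamma)>\ell_0\}\cup\{\infty\},$$
where $\infty$ is the complete structure. Fix a basis $\mu,\lambda$ of $H_1(T;\Z)$. Let $u,v$ be the complex lengths of $\mu,\lambda$, so that $xu+yv=2\pi i$ at $\gamma=x\mu+y\lambda$. The visual area is $\mathcal A=|\im(u\bar v)|$.

By (b), and by the theory of Thurston and Neumann--Zagier near $\infty$ \cite{Th,N-Z}, $\Omega$ is a Riemann surface on which $u$ and $v$ are holomorphic. Both have a simple zero at $\infty$ and change sign under $\gamma\mapsto-\gamma$. Since $\mathcal A>0$ away from $\infty$, the quotient $\tau=u/v$ is holomorphic on $\Omega$ and never real. Its value $\tau_0$ at $\infty$ is the shape of the cusp. Replacing $\lambda$ by $-\lambda$ if necessary, we assume $\im\tau>0$. Put $w=\im\tau_0$. Then
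$$\mathcal A=|v|^2\im\tau,\qquad \ell(\mu+t\lambda)^2=|\tau_0+t|^2/w .$$

The complex volume $V=\Vol+2\pi^2i\,CS\in\C/\pi^2i\Z$, where $CS$ is the Chern--Simons invariant, is an invariant of oriented hyperbolic manifolds. If $\gamma\in\Omega$ is a primitive integral class and $\mathcal L$ is the complex length of the core of $Y(\gamma)$, then
\begin{equation}\label{yoshida}
V(Y(\gamma))=V(Y)-\frac{\pi}{2}\mathcal L\pm if(\gamma),\qquad
f(\gamma)=\frac14\int_\infty^\gamma(v\,du-u\,dv).
\end{equation}
This is the formula of Neumann--Zagier and Yoshida \cite{N-Z,Y}; see \cite{Mey} for cusped manifolds and \cite{K-K} for arbitrary paths of representations. The sign depends on conventions and will play no role.

The whole point of what follows is that \emph{the constants in $O(\ )$ do not depend on $Y$, $\mu$ or $\lambda$.}

\begin{lemma}\label{schwarz}
There is a universal $\ell_1>\ell_0$ such that for $\ell(\gamma)\geq\ell_1$
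$$\tau(\gamma)-\tau_0=O\big(w\,\ell(\gamma)^{-2}\big),\qquad f(\gamma)=O\big(\ell(\gamma)^{-4}\big).$$
\end{lemma}

\begin{proof}
The surface $\Omega$ is not conformally $\C$. Otherwise $\tau$ would be constant by Liouville's theorem, so $v$ would be bounded and hence constant. Thus there is a conformal map $\zeta$ of $\Omega$ onto the unit disk with $\zeta(\infty)=0$. The holomorphic involution $\gamma\mapsto-\gamma$ becomes $\zeta\mapsto-\zeta$, so $\tau$ is an even function of $\zeta$.

The function $v/\zeta$ is holomorphic and has no zeros, and the logarithm of a positive harmonic function is superharmonic. Therefore
$$\log\big(\mathcal A/|\zeta|^2\big)=\log|v/\zeta|^2+\log\im\tau$$
is superharmonic. As $|\zeta|\to1$ we have $\ell(\gamma)\to\ell_0$. By Theorem \ref{HK}(c) and the minimum principle, $\mathcal A/|\zeta|^2\geq C^{-1}\ell_0^{-2}$ everywhere. Using (c) again,
\begin{equation}\label{zeta}
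|\zeta(\gamma)|\leq C\ell_0/\ell(\gamma).
\end{equation}

The function $(\tau-\tau_0)/(\tau-\bar\tau_0)$ is even, vanishes at $\zeta=0$, and has modulus less than one. By the Schwarz lemma its modulus is at most $|\zeta|^2$. Hence
$$|\tau-\tau_0|\leq \frac{2w|\zeta|^2}{1-|\zeta|^2}.$$
For $|\zeta|\leq1/2$ this gives $\im\tau\geq w/3$, and so $|v|^2=\mathcal A/\im\tau=O(1/w)$. For $|\zeta|\leq1/4$, the Schwarz lemma now gives $|v|^2=O(|\zeta|^2/w)$, and Cauchy's estimate gives $d\tau/d\zeta=O(w|\zeta|)$. Since $v\,du-u\,dv=v^2d\tau$, we get $f=O(|\zeta|^4)$. Take $\ell_1=4C\ell_0$ and apply (\ref{zeta}).
\end{proof}

\begin{theorem}\label{hyp}
There is a universal constant $n_1$ with the following property. Let $Y$ be hyperbolic, let $\mu,\lambda$ be a basis for the homology of a boundary torus, and let $|n|\geq n_1$. Call the slopes $\mu$ and $\mu+n\lambda$ by the names $\alpha$ and $\beta$, in such an order that $\ell(\alpha)\geq\ell(\beta)$. Then $Y(\alpha)$ is hyperbolic, and either
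\begin{enumerate}
\item[(i)] $\Vol(Y(\beta))<\Vol(Y(\alpha))$, or
\item[(ii)] $Y(\beta)$ is hyperbolic and $V(Y(\beta))\neq V(Y(\alpha))$.
\end{enumerate}
\end{theorem}

\begin{proof}
After changing the basis and the sign of $n$, we may assume $\alpha=\mu$, $\beta=\mu+n\lambda$ and $\im\tau>0$. The parallelogram spanned by $\alpha$ and $\beta$ has area $|n|$, so $\ell(\alpha)\geq\sqrt{|n|}$. Hence $Y(\alpha)$ is hyperbolic for large $|n|$. Assume that (i) fails.

We first show that $\beta$ is long too. Let $m\geq1$ be the least integer with $m\ell(\beta)\geq\ell_0$. The coefficient $m\beta$ gives a hyperbolic orbifold with underlying space $Y(\beta)$. Its volume is at least $\Vol(Y(\beta))$, because a manifold cover of degree $d$ maps to $Y(\beta)$ with degree $d$. By Theorem \ref{HK}(c),
$$\frac{1}{Cm^2\ell(\beta)^{2}}\leq\Vol(Y)-\Vol(Y(\beta))\leq\Vol(Y)-\Vol(Y(\alpha))\leq \frac{C}{\ell(\alpha)^{2}}.$$
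So $m\ell(\beta)\geq\ell(\alpha)/C$. If $m\geq2$ then $m\ell(\beta)<2\ell_0$, which is impossible for large $|n|$. Thus $m=1$, the manifold $Y(\beta)$ is hyperbolic, and Lemma \ref{schwarz} applies to both slopes.

Put $A=|\tau_0|$ and $B=|\tau_0+n|$. We have
$$A/C\leq B\leq A,\qquad A\geq|n|/2,\qquad w\leq B.$$
Since $\ell(\alpha)^2=A^2/w$ and $\ell(\beta)^2=B^2/w$, Lemma \ref{schwarz} gives, for $\gamma=\alpha$ and $\gamma=\beta$,
$$\tau(\gamma)-\tau_0=O(w^2/A^2)=O(1),\qquad f(\gamma)=O(w^2/A^4)=O(A^{-2}).$$
In both fillings $\lambda$ is parallel to the core. The complex lengths of the cores are therefore
$$v(\alpha)=\frac{2\pi i}{\tau(\alpha)},\qquad v(\beta)=\frac{2\pi i}{\tau(\beta)+n};$$
the signs are correct because both numbers have positive real part. For large $|n|$,
$$|v(\alpha)-v(\beta)|=\frac{2\pi\,(|n|+O(1))}{(A+O(1))(B+O(1))}\geq\frac{|n|}{A^2}.$$
If the complex volumes were equal, (\ref{yoshida}) would give
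$$\frac\pi2\big(v(\alpha)-v(\beta)\big)+O(A^{-2})\in\pi^2i\Z.$$
The left side is $O(1/|n|)$, so it is zero. Then $|n|/A^2=O(A^{-2})$, that is $|n|=O(1)$.
\end{proof}

To pass from hyperbolic manifolds to all links we use the torus (JSJ) decomposition. A Seifert manifold with boundary which lies in $S^3$ contains no Klein bottle and no non-separating torus. So its base is planar, and it is either a solid torus, or $T^2\times I$, or its base orbifold has negative Euler characteristic. In the last case we call it \emph{large}; its fibration is then unique up to isotopy.

Call a link exterior \emph{regular} if it is irreducible and is neither a solid torus nor $T^2\times I$. An exterior is regular exactly when tori cut it into hyperbolic pieces and large Seifert pieces so that adjacent Seifert pieces have different fibre slopes. Such a decomposition is unique up to isotopy. For a regular exterior $M$ put
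$$\kappa(M)=\sum(b+e-2),$$
summed over the Seifert pieces, where $b$ counts the boundary tori of a piece and $e$ its exceptional fibres.

Let $P$ be a pair of pants. A \emph{block decomposition} of $M$ is a decomposition along tori, possibly compressible, into hyperbolic manifolds, solid tori and copies of $P\times S^1$. It is \emph{wasteful} if some solid torus is glued to a copy of $P\times S^1$ so that its meridian meets the fibre at most once.

\begin{lemma}\label{blocks}
Suppose the hyperbolic blocks in a block decomposition of a regular exterior $M$ have total volume $\Vol(M)$. Then there are at least $\kappa(M)$ copies of $P\times S^1$, and more than $\kappa(M)$ if the decomposition is wasteful.
\end{lemma}

\begin{proof}
Suppose a solid torus $U$ is glued wastefully to $Q=P\times S^1$. If the intersection number is one, $U\cup Q=T^2\times I$, and we absorb it into a neighbouring block. If it is zero, $U\cup Q$ is a connected sum of two solid tori. The summing sphere bounds a ball in $M$, and this ball together with $U\cup Q$ is a solid torus, which we take as one block. In both cases the number of copies of $P\times S^1$ drops. The total hyperbolic volume does not increase, and it cannot fall below $\Vol(M)$.

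It remains to see that a decomposition which is not wasteful has exactly $\kappa(M)$ copies. No solid torus is glued to a hyperbolic block, since filling decreases $\Vol$ strictly. As $\partial M\neq\emptyset$, every solid torus is glued to some $P\times S^1$, with at most two on each copy. Each copy with its solid tori is a large Seifert manifold with $b+e-2=1$. Merging neighbours whose fibres agree produces the torus decomposition, and $b+e-2$ is additive under merging.
\end{proof}

Suppose $L$ has regular exterior. Each side of a decomposing torus or of a boundary torus carries a \emph{mark}: the cusp shape of a hyperbolic piece, the fibre slope of a Seifert piece, or the meridian of a component of $L$. Choose one side, orient the torus as its boundary, and choose an oriented basis of homology. The two marks become points $s,s'$ of ${\bf H}\cup\Q\cup\{\infty\}$, where ${\bf H}$ is the upper half plane. The \emph{type} of the torus is the pair $(s,s')$ modulo the diagonal action of $SL_2(\Z)$ and the change of side $(s,s')\mapsto(-\bar s',-\bar s)$. Isotopic links have the same types, counted with multiplicity.

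\begin{lemma}\label{types}
If $s,s'\neq\infty$ and $|n|\geq8$, then $(s,s')$ and $(s,s'+n)$ have different types.
\end{lemma}

\begin{proof}
Suppose the types agree. The type determines the hyperbolic distance between two shapes, the normalized length of a slope in a shape, or the intersection number of two slopes, as the case may be. With imaginary parts and denominators fixed, each of these is a strictly increasing function of $|s'-s|$. So $|s'-s|=|s'+n-s|$, that is $\re(s'-s)=-n/2$.

We tell the two pairs apart by a version of the Rademacher function (compare \cite{A}). Let $E_2(z)=1-24e^{2\pi iz}-\cdots$ be the Eisenstein series of weight two, and put
$$\theta=\re\Big(\big(E_2(z)-\frac{3}{\pi\im z}\big)dz\Big).$$
This form is $SL_2(\Z)$-invariant and changes sign under $z\mapsto-\bar z$, and $d\theta$ is $-3/\pi$ times the area form. It decays exponentially along vertical rays. So its integral $R(s,s')$ along the geodesic from $s$ to $s'$ converges, and depends only on the type.

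Apply Stokes' theorem to the triangle with vertices $s,\infty,s'$, truncated by horocycles at its ideal vertices. The area term is at most $3$ in absolute value. In the limit the horocycle at $\infty$ contributes $\re(s'-s)$. If $s=a/b$ in lowest terms, an element $z\mapsto{\rm const}-1/(b^2(z-s))$ of $SL_2(\Z)$ shows that the horocycle at $s$ contributes at most $1/|s'-s|\leq2/|n|$ in absolute value. The same holds at $s'$. Thus
$$|R(s,s')-R(s,\infty)-R(\infty,s')+n/2|\leq3+4/|n|.$$
The same argument for $s'+n$, with $R(\infty,s'+n)=R(\infty,s')$, gives
$$|R(s,s'+n)-R(s,\infty)-R(\infty,s')-n/2|\leq3+4/|n|.$$
Since $R(s,s')=R(s,s'+n)$, we obtain $|n|\leq6+8/|n|$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n_0=\max(n_1,8)$. Suppose that $c$ is essential, $|n|\geq n_0$, and $L_n$ is isotopic to $L$.

The sublinks which split off from $L\cup c$ are not affected by the twist. By uniqueness of the split decomposition we may discard them, and $c$ remains essential. So the exterior $X$ of $L\cup c$ is irreducible. It is regular, because $L$ is not empty and $L\cup c$ is not the Hopf link.

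Let $\mu,\lambda$ be the meridian and the preferred longitude of $c$, oriented so that the exteriors of $L$ and $L_n$ are $X(\mu)$ and $X(\mu+n\lambda)$. Let $Y$ be the piece of $X$ adjacent to $c$. It has at least one more boundary torus.

\smallskip
{\em Case 1: $Y$ is hyperbolic.} Name the two slopes $\alpha,\beta$ as in Theorem \ref{hyp}. Then
\begin{align*}
\Vol(X(\alpha))&=\Vol(X-Y)+\Vol(Y(\alpha)),\\
\Vol(X(\beta))&\leq\Vol(X-Y)+\Vol(Y(\beta)).
\end{align*}
This excludes alternative (i), so (ii) holds. The two exteriors have the same oriented hyperbolic pieces, counted with multiplicity. Cancelling the pieces in $X-Y$, we get an orientation preserving homeomorphism $Y(\alpha)\to Y(\beta)$. This contradicts (ii).

\smallskip
From now on $Y$ is a large Seifert manifold with fibre $\varphi=x\mu+y\lambda$, where $x,y$ are coprime. The two filling slopes meet $\varphi$ in $|y|$ and $|y-nx|$ points.

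\smallskip
{\em Case 2: $x\neq0$ and both numbers are at least $2$.} Each filling adds one exceptional fibre to $Y$ and leaves it large. So the torus decompositions of the two exteriors come from that of $X$.

An exceptional fibre has an invariant $a/b\in\Q/\Z$, where $(a,b)$ are the coordinates of the regular fibre in an oriented meridian-longitude basis. Comparing the lists of these invariants gives
$$\frac xy\equiv\frac x{y-nx}\pmod 1.$$
Both fractions are reduced, so $y-nx=-y$ and $2x/y\in\Z$. Then $|y|=2$ and $|nx|=4$, a contradiction.

\smallskip
{\em Case 3: $x\neq0$ and one number is at most $1$.} The other is at least $2$. As in Case 2, the exterior $M$ belonging to the latter is regular. Cut the Seifert pieces of $X$ along vertical tori into solid tori and copies of $P\times S^1$, and add the filling solid torus. This is a block decomposition of $M$ with hyperbolic volume $\Vol(M)$ and with $\kappa(M)$ copies of $P\times S^1$. Regluing the last solid torus gives a wasteful decomposition of the other exterior, with the same blocks. The exteriors are homeomorphic, so this contradicts Lemma \ref{blocks}.

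\smallskip
{\em Case 4: $x=0$, so that $\varphi=\lambda$.} On no boundary torus of $Y$ is $\varphi$ a meridian of $L$. Otherwise a vertical annulus would extend to a disk bounded by $c$ and meeting $L$ once. Both fillings add a regular fibre to $Y$, and there are three possibilities for $Y(\mu)$.

(a) $Y(\mu)$ is a solid torus. It has one exceptional fibre, of order $r\geq2$. Two regular fibres then have linking number $rr'$ in $S^3$, with $r'$ prime to $r$. This is not zero, whereas $lk(c,\lambda)=0$.

(b) $Y(\mu)$ is large. The torus decompositions of both exteriors again come from that of $X$. Consider any Seifert piece $Z$ of a link exterior whose oriented fibre $\psi$ is not a meridian on a boundary torus of the exterior. On each torus $T_j\subset\partial Z$ the mark on the outer side determines a class $\xi_j\in H_1(T_j;\R)$ with $\xi_j\cdot\psi=1$: it is proportional to the mark if that is a slope, and orthogonal to $\psi$ if it is a shape. In $H_1(Z;\R)$ we have $\sum\xi_j=e(Z)\psi$ for a real number $e(Z)$, the Euler number relative to the marks. The sum of the $e(Z)$ over all such pieces is an isotopy invariant.

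In $H_1(Y;\R)$ there is a relation $\sum\xi_j\pm\mu=e\lambda$. Hence the Euler numbers of $Y(\mu)$ and $Y(\mu+n\lambda)$ differ by $\pm n$. The other pieces and the marks around them do not change. So $L$ and $L_n$ are not isotopic.

(c) $Y(\mu)=T^2\times I$, that is $Y=P\times S^1$. If $Y=X$, then $L$ is the Hopf link and $c$ is an essential curve with framing zero on the torus between its components. So $\varphi$ is a meridian of $L$, which was excluded.

Otherwise the two neighbours of $Y$, one of which may be a component of $L$, become adjacent after filling. Neither of their marks is $\varphi$. In a basis with $\varphi=\infty$, the marks form a pair $(s,s')$ for $L$ and $(s,s'\pm n)$ for $L_n$. If the neighbours are Seifert pieces whose fibres agree for one link, they do not agree for the other, and the numbers of pieces differ. If this does not happen, the lists of types for $L$ and $L_n$ agree except at this torus, where they differ by Lemma \ref{types}. In both events $L$ and $L_n$ are not isotopic.
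\end{proof}

\section{Historical background (nugatory crossings) and covers of prime power degree.}

Twists along unknotted circles were introduced by Fox \cite{Fo}, in 1958. X.-S.~Lin asked whether a crossing change which preserves an oriented knot must be nugatory \cite[Problem 1.58]{Ki}. The same question for $\bar t_{2n}$ moves is the generalized nugatory (or cosmetic) crossing conjecture.

Most known results concern special classes of knots. Scharlemann and Thompson \cite{S-T} settled the unknot using work of Gabai, and Torisu \cite{To} settled two-bridge knots. Kalfagianni \cite{Ka} proved the conjecture for fibered knots in all orders. For ordinary crossing changes there are further results on genus one knots \cite{B-F-K-P,I}, on knots whose double branched cover is an L-space \cite{L-M}, and on special alternating knots \cite{Bo}. Balm \cite{Ba} reduced the problem for satellite knots, in orders at least six, to their patterns.

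Other results concern one twist family at a time. Kouno, Motegi and Shibuya \cite{K-M-S} showed that a knot can recur only finitely often under twisting along a fixed essential circle. Kotelskiy, Lidman, Moore, Watson and Zibrowius \cite{K-L-M-W-Z} proved an asymptotic form of the conjecture with Khovanov homology. For cosmetic fillings of a hyperbolic manifold, Bleiler, Hodgson and Weeks \cite{B-H-W} used short core geodesics to prove finiteness. Futer, Purcell and Schleimer \cite{F-P-S} made this effective in terms of the shortest geodesic. These bounds depend on the family, while that of Theorem \ref{main} does not. The proof in Section 1 never has to recognize the core among the other short geodesics.

Przytycki, following Fox, showed that $n$ twists along a circle of linking number zero preserve $H_1(M_K^{(s)};\Z_n)$, where $M^{(s)}_K$ is the $s$-fold cyclic branched cover \cite[Corollary 2.3]{P}. We will iterate this observation up a tower of covers and compare signatures at each level. Signature defects of iterated $p$-covers were used by Cha \cite{Ch} to study concordance.

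A finite covering $\tilde Y\to Y$ of closed oriented 3-manifolds has a \emph{signature defect} $\delta(\tilde Y\to Y)$ \cite{A-P-S}. It depends only on the oriented diffeomorphism type of the covering, is additive over components, and changes sign with the orientation. For a covering $\tilde W\to W$ of compact oriented 4-manifolds, of degree $D$,
\begin{equation}\label{aps}
D\,\sigma(W)-\sigma(\tilde W)=\delta(\partial\tilde W\to\partial W).
\end{equation}
For a cyclic covering of degree $d$, branched along a closed oriented surface $F$ in the interior, Hirzebruch's formula \cite{Hi} adds a term:
\begin{equation}\label{hirz}
d\,\sigma(W)-\sigma(\tilde W)=\delta(\partial\tilde W\to\partial W)+\frac{d^2-1}{3d}\,F\cdot F.
\end{equation}

Let $K,c,n,p$ be as in Theorem \ref{pgroup}. In this section $X$ is the exterior of $c$ alone, a solid torus containing $K$. Let $U$ and $U'$ be the solid tori which fill $X$ along $\mu$ and $\mu+n\lambda$. Glue $I\times X$, $I\times U$ and $I\times U'$ to the three sides of $({\rm triangle})\times\partial X$, and call the result $W$. Its boundary consists of
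$$X\cup U=S^3,\qquad X\cup U'=S^3,\qquad U\cup U'=\Lambda .$$
The two spheres receive opposite orientations. The lens space $\Lambda$ has fundamental group $\Z_{|n|}$, generated by $\lambda$. Capping the spheres by balls turns $W$ into a disk bundle over $S^2$ with circle fibre $\lambda$ and Euler number $\varepsilon|n|$, where $\varepsilon=\sigma(W)=\pm1$.

For $d$ dividing $n$, let $\Lambda_d$ be the connected $d$-fold cover of $\Lambda$. It bounds the disk bundle of Euler number $\varepsilon|n|/d$, which covers the previous bundle with branching along the zero section. By (\ref{hirz}),
\begin{equation}\label{lens}
\delta(\Lambda_d\to\Lambda)=\varepsilon\Big(d-1-\frac{(d^2-1)|n|}{3d}\Big).
\end{equation}

Fix $s\geq1$. Put $Y_0=M_K^{(s)}$, and let $Y_{j+1}\to Y_j$ be the regular cover with group $H_1(Y_j;\Z_p)$. Let $N_j$ be the degree of the branched cover $Y_j\to S^3$, and let $X_j\subset Y_j$ be the preimage of $X$. Define $Y_j'$ in the same way from $K_n$. Since $K_n$ is isotopic to $K$, the two towers are orientation preservingly diffeomorphic.

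\begin{lemma}\label{tower}
For every $j\geq0$:
\begin{enumerate}
\item[(a)] $X_j\to X$ is trivial over $\partial X$, and filling $X_j$ with $N_j$ copies of $U'$ gives $Y_j'$;
\item[(b)] the manifold $W_j$, built like $W$ from $X_j$ and $N_j$ copies each of $U$ and $U'$, has signature $\varepsilon N_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j=0$, (a) holds because $lk(c,K)=0$. The manifold $W_0$ is the $s$-fold cyclic cover of $W$ branched along $I\times K$. Cap the two spheres in $\partial W$ by two copies of $B^4$ containing the same pushed-in Seifert surface; this is possible because $K_n$ is isotopic to $K$. The branch set becomes a closed surface $F$. We have $F\cdot F=0$, since a twist of linking number zero preserves the preferred framing of $K$. The cover is trivial over $\Lambda$, and the covers of the two balls have opposite signatures. So (\ref{hirz}) and Novikov additivity give $\sigma(W_0)=\varepsilon s$.

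Assume the lemma for $j$. Since $p$ divides $n$, the meridians of $U$ and $U'$ agree modulo $p$. Hence $H_1(Y_j;\Z_p)$, $H_1(Y'_j;\Z_p)$ and $H_1(W_j;\Z_p)$ are the same quotient of $H_1(X_j;\Z_p)$. The corresponding cover $\tilde W\to W_j$, of degree $D$ say, restricts to $Y_{j+1}$ and $Y'_{j+1}$.

The branched cover $Y_j\to S^3$ is regular, because $\pi_1(Y_j)$ is characteristic in $\pi_1(Y_0)$. Its deck group permutes the $N_j$ lifts of $c$ transitively. So they all have the same order $d\in\{1,p\}$ in $H_1(Y_j;\Z_p)$. Thus $X_{j+1}$ has $N=DN_j/d$ boundary tori, and $\partial\tilde W$ contains $N$ copies of $\Lambda_d$. In (\ref{aps}) the defects of $Y_{j+1}\to Y_j$ and $Y'_{j+1}\to Y'_j$ cancel. By (\ref{lens}),
$$\sigma(\tilde W)=\varepsilon DN_j-N\,\delta(\Lambda_d\to\Lambda)
=\varepsilon N\Big(1+\frac{(d^2-1)|n|}{3d}\Big).$$

On the other hand, $\tilde W$ is itself built from three 3-manifolds whose common boundary consists of $N$ tori. By Wall's theorem \cite{Wa}, its signature is that of a form on a subquotient of a Lagrangian subspace of $H_1(\partial X_{j+1};\R)$. Hence $|\sigma(\tilde W)|\leq N$. It follows that $d=1$, so $\tilde W=W_{j+1}$ and $\sigma(W_{j+1})=\varepsilon N_{j+1}$.
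\end{proof}

\begin{proof}[Proof of Theorem \ref{pgroup}]
By Lemma \ref{tower}(a), each lift of $c$ to $M^{(s)}_K$ lies in every subgroup $\pi_1(Y_j)$. These subgroups form the mod $p$ derived series. So the lift is trivial in every finite $p$-group quotient of $\pi_1(M_K^{(s)})$.

It remains to show that a homomorphism $h$ from $\pi'$ to a finite $p$-group $G$ factors through some $\pi_1(M_K^{(s)})$. The Alexander polynomial is not zero modulo $p$, so ${\rm Hom}(\pi',\Z_p)$ is finite. By induction over central extensions, ${\rm Hom}(\pi',G)$ is finite. Conjugation by a meridian $m$ permutes this set, so some power $m^s$ fixes $h$. Finally, $\pi_1(M_K^{(s)})$ is the quotient of $\pi'$ by the relations $m^sgm^{-s}=g$.
\end{proof}

\section{Applications and Speculations}

We first record two consequences of Section 1.

\begin{corollary}
If $c$ is essential for $L$, no link type occurs more than $n_0$ times among the links $L_n$, $n\in\Z$.
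\end{corollary}

\begin{proof}
The circle $c$ is essential for each $L_a$, and $L_b=(L_a)_{b-a}$. So if $L_a$ and $L_b$ are isotopic, then $|a-b|<n_0$.
\end{proof}

\begin{corollary}
Let $J$ be a knot with hyperbolic exterior in a closed oriented 3-manifold $M$, with any framing. If $|n|\geq n_1$, the result of $1/n$ surgery on $J$ is not orientation preservingly homeomorphic to $M$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{hyp} to the exterior of $J$.
\end{proof}

\begin{example}\label{ex}
Let $L$ be the closure of the 2-braid $\sigma_1^{-n}$, $n>0$, and let $c$ be its axis. Then $c$ is essential and $L_n$ is the mirror image of $L$. So Theorem \ref{main} fails for every $n$ if mirror images are identified, and volume alone could not prove it. For $n=1$ both links are trivial knots, and for $n=2$ both are Hopf links. Hence $n_0\geq3$.
\end{example}

Next we apply Theorem \ref{pgroup}. A Seifert surface is \emph{free} if its exterior is a handlebody.

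\begin{theorem}\label{free}
Let $K$ be a knot of genus $g$, all of whose minimal genus Seifert surfaces are free. Suppose its Alexander polynomial has degree $2g$ and leading coefficient not divisible by the prime $p$. Then $K$ has no cosmetic $\bar t_{2n}$ move with $n$ divisible by $p$.
\end{theorem}

\begin{proof}
Let $c$ be the crossing circle of such a move. The link $K\cup c$ is not split. By Gabai's theorem (\cite[Corollary 2.4]{Ga}; see also \cite{S-T}), some Seifert surface $F$ disjoint from $c$ has minimal genus for all but at most one of the knots $K_t$. Since $K$ and $K_n$ have the same genus, $F$ has minimal genus for $K$. Let $H$ be the exterior of $F$.

The twice punctured disk bounded by $c$ meets $F$ in circles and one arc joining the punctures. Shrink the disk to a thin neighbourhood of that arc. This isotopes $c$, in $S^3-K$, to a simple closed curve on $\partial H$.

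The groups $\pi_1(F)$ and $\pi_1(H)$ are free of rank $2g$. The two push-offs $\pi_1(F)\to\pi_1(H)$ act on homology by a Seifert matrix and its transpose, so they are isomorphisms on homology modulo $p$. By Burnside's basis theorem, the image of either push-off maps onto every finite $p$-group quotient of $\pi_1(H)$.

Let $G$ be a finite $p$-group. Applying the last remark to homomorphisms into $G\times G$, we see that each restriction map
$${\rm Hom}(\pi_1(H),G)\to{\rm Hom}(\pi_1(F),G)$$
is injective. Both sets have $|G|^{2g}$ elements, so it is bijective. The group $\pi'$ is an infinite chain of copies of $\pi_1(H)$ amalgamated along copies of $\pi_1(F)$. Therefore every homomorphism $\pi_1(H)\to G$ extends to $\pi'$.

By Theorem \ref{pgroup}, all these homomorphisms kill $c$. Free groups are residually finite $p$-groups, so $c$ is null-homotopic in $H$. By Dehn's lemma it bounds a disk in $H$. So the move is nugatory, a contradiction.
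\end{proof}

\begin{proof}[Proof of Corollary \ref{alt}]
For an alternating knot the Alexander polynomial has degree $2g$ \cite{Cr}. If a minimal genus Seifert surface were not free, its exterior would contain a closed surface incompressible in $S^3-K$. Every curve on that surface would have linking number zero with $K$. But by Menasco's theorem \cite{Me}, a closed incompressible surface in the complement of a prime alternating knot contains a curve isotopic to a meridian. So Theorem \ref{free} applies.
\end{proof}

The freeness hypothesis also holds for every knot whose exterior contains no closed essential surface. If such a knot has a monic Alexander polynomial of degree $2g$, it therefore satisfies the conjecture in all orders $|n|\geq2$, whether or not it is fibered.

Two things are left undone. First, we have not computed $n_0$. The constants in \cite{H-K} are explicit, so a value could be extracted from Section 1, but it would be far above the lower bound of Example \ref{ex}. Second, neither method reaches ordinary crossing changes. The first needs a long slope, and the second needs a prime dividing $n$ so that the covers extend over $W_j$. For $2\leq|n|<n_0$, Theorem \ref{pgroup} gives no information on knots with trivial Alexander polynomial, and these seem the natural knots to study next.

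\end{document}
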